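# Intervals in the spectrum of skew-shift Schrödinger operators at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krüger proved that the Schrödinger operator with analytic potential $\lambda f(\alpha n^2)$ has intervals in its spectrum when $\lambda$ is large. We remove the largeness assumption. For every $\lambda>0$ and almost every $\alpha$, the spectrum contains an interval on which the Lyapunov exponent is positive. For $\lambda f(\alpha n^d)$ with $d\ge3$, the spectrum contains an interval for every $\lambda>0$ and every irrational $\alpha$. We also locate spectral intervals at weak coupling and sharpen Krüger's theorem at strong coupling.

## 1. Results

Let $f:\mathbb T\to\mathbb R$ be real-analytic and non-constant, $\lambda>0$, $\alpha$ irrational and $d\ge2$. For $\omega\in\mathbb T^d$ define on $\ell^2(\mathbb Z)$
$$(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),$$
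$$V(n)=\lambda f(\theta_n),\qquad \theta_n=\omega_0+\omega_1n+\dots+\omega_{d-1}n^{d-1}+\alpha n^d .$$
Substituting $n+1$ for $n$ defines the skew-shift $T$, an affine map of $\mathbb T^d$ with $\theta_n\circ T=\theta_{n+1}$. It is minimal and uniquely ergodic, so the spectrum $\Sigma$ does not depend on $\omega$. Let $\gamma(E)$ be the Lyapunov exponent. For $c>0$ and $\nu>1$, write $\alpha\in DC(c,\nu)$ if $\|q\alpha\|\ge cq^{-\nu}$ for all $q\ge1$.

### Previous results

For $d=2$, $\Sigma$ is expected to be an interval and $\gamma$ to be positive at every coupling [3, Ch. 15], [11]. The best result on intervals is Krüger's [14]: if $\alpha\in DC(c,2)$ and $\lambda>\lambda_0(f,c,\delta)$, then
$$\lambda^{-1}\Sigma\supset\mathcal E_\delta=\{f(y):|f'(y)|\ge\delta\}.$$
Bourgain, Goldstein and Schlag [5] proved positivity of $\gamma$ and localization at large coupling. For the cosine at arbitrary coupling, Bourgain [4] obtained point spectrum whose closure has positive measure, for a positive-measure set of $\alpha$.

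Among related models, the spectrum is an interval for non-integer powers of $n$ [13], and for a class of strongly coupled multi-frequency potentials [10]. Localization at every coupling was recently proved for the unbounded potential $\tan\pi(\theta+\alpha n^2)$ [15]. In contrast, generic continuous sampling functions on $\mathbb T^2$ give Cantor spectrum [1].

To my knowledge, no interval in $\Sigma$ was known outside the large-coupling regime, even for the cosine.

### New results

**Theorem A (every coupling).** Let $\lambda>0$ be arbitrary.

1. If $d=2$, then for almost every $\alpha$ the spectrum contains a nonempty open interval on which $\gamma$ is bounded below by a positive constant.
2. If $d\ge3$, then for every irrational $\alpha$ the spectrum has nonempty interior, and $\gamma>0$ on a positive-measure subset of that interior.

**Theorem B (weak coupling).** For every nonempty open interval $J\subset(-2,2)$ there is $\lambda_1(J,f,d)>0$ such that, for $0<\lambda<\lambda_1$, the set $\Sigma\cap J$ contains an interval. This holds for almost every $\alpha$ if $d=2$, and for every irrational $\alpha$ if $d\ge3$.

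**Theorem C (strong coupling).** Suppose that $d=2$ and $\alpha\in DC(c,\nu)$, or that $d\ge3$ and $\alpha$ is any irrational number. There are $\kappa,\lambda_0>0$, depending only on $f,d$ (and on $c,\nu$ if $d=2$), such that
$$\lambda^{-1}\Sigma\supset[\min f+\lambda^{-\kappa},\ \max f-\lambda^{-\kappa}]\qquad(\lambda>\lambda_0).$$

Theorem C contains Krüger's theorem, since $\mathcal E_\delta$ is a compact subset of $(\min f,\max f)$. It also covers energies that lie in no $\mathcal E_\delta$, such as $0$ for $f(y)=\sin^32\pi y$.

For $d=2$, the exceptional null set in Theorems A and B may depend on $f$ and $\lambda$. We do not prove the full conjecture that $\Sigma$ has no gaps.

### Method and quoted results

We apply a $T$-invariant distribution to the logarithm of a finite-volume determinant. In the limit this gives a nonzero function $W$ in the Hardy space $H^2$ of the upper half-plane. Its imaginary part vanishes off $\Sigma$, and its real part vanishes almost everywhere on $\{\gamma=0\}$. Continuity of $\operatorname{Im}W$ then produces intervals.

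The distribution is the classical obstruction to the cohomological equation for skew-shifts, due to Katok; see [2, §5]. Section 5 adapts the scheme of [5, 9].

Besides textbook facts, we use the following results. The transfer matrices $A_I$ are defined in §2.

* **Johnson's theorem** [12]. For $E\in\mathbb R\setminus\Sigma$, the transfer cocycle is uniformly hyperbolic.
* **Kotani theory** [6, 16]. For almost every $E$ with $\gamma(E)=0$, the cocycle is conjugate to rotations by some $B\in L^2(\mathbb T^d,SL_2(\mathbb R))$. In particular, $\sup_I\int\|A_I\|\,d\omega<\infty$.
* **Avalanche principle** [9]. Suppose $B_1,\dots,B_m\in SL_2(\mathbb R)$ satisfy $\|B_j\|\ge\mu>m$ and $\|B_{j+1}\|\|B_j\|<\mu^{1/2}\|B_{j+1}B_j\|$, with $\mu$ large. Then
$$\log\|B_m\cdots B_1\|=\sum_{j=1}^{m-1}\log\|B_{j+1}B_j\|-\sum_{j=2}^{m-1}\log\|B_j\|+O(m/\mu).$$
* **Cartan's estimate** [8, Lecture 11]. If $w\le0$ is subharmonic on $|\zeta|<10$ and $w(0)\ge-m$, then $|\{s\in[-2,2]:w(s)<-t\}|\le Ce^{-t/(Cm)}$.
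* **Hardy spaces** [7]. If $F\in H^2$, then $\|\operatorname{Re}F\|_{L^2(\mathbb R)}=\|\operatorname{Im}F\|_{L^2(\mathbb R)}$. A function in $H^1$ or $H^2$ that is real almost everywhere on an open interval extends across it by reflection. If it is real almost everywhere on $\mathbb R$, it is zero.

**Notation.** Put $e(t)=e^{2\pi it}$, $g=f-\int f$ and $\partial_j=\partial/\partial\omega_j$. When $d=2$ we also write $\omega_2=\alpha$. Fix $\rho\in(0,1)$ and $F_0$ such that $f$ is holomorphic and bounded by $F_0$ on $|\operatorname{Im}y|\le2\rho$. Set
$$R=2\lambda F_0+20,\qquad S=\log 4R .$$
Then $\Sigma\subset(-R,R)$. Constants $C$ may depend on $f,d,c,\nu$. Any other dependence is shown by a subscript.

## 2. Transfer matrices

For an integer interval $I=[a,b]$ let
$$A_I=A(z-V(b))\cdots A(z-V(a)),\qquad A(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.$$
With $v=(1,-i)^T$, define
$$P_I=v^*A_Iv,\qquad r_I^-=\frac{\bar v^*A_Iv}{P_I},\qquad r_I^+=\frac{v^*A_I\bar v}{P_I}.$$
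The usual formula for the entries of $A_I$ gives $P_I=\det(z-\widetilde H_I)$. Here $\widetilde H_I$ is the restriction of $H_\omega$ to $I$, with $-i$ added to the potential at each endpoint.

**Lemma 1.** Let $\operatorname{Im}z\ge0$, and let $I'$ be adjacent to $I$ on its right.

(a) $|P_I|\ge2$ and $|r_I^\pm|<1$. For real $z$, $|P_I|=\|A_I\|+\|A_I\|^{-1}$.

(b) $P_{I\cup I'}=P_IP_{I'}(1+r_I^-r_{I'}^+)/2$.

(c) We have
$$|r^-_{I\cup I'}-r^-_{I'}|\le\frac{2|P_I|}{|P_{I'}P_{I\cup I'}|},\qquad |r^+_{I\cup I'}-r^+_I|\le\frac{2|P_{I'}|}{|P_IP_{I\cup I'}|}.$$

(d) Allow $z$ and $V$ to be arbitrary complex numbers. If $|z-V(n)|\ge t\ge10$ on $I$, then $|P_I|\ge\frac12(t-1)^{|I|}$ and $r_I^\pm=1+O(1/t)$. If $|V|\le\lambda F_0$ and $|z|\ge R$, then $r_I^\pm=1-2i/z+O(R|z|^{-2})$.

*Proof.* Transposition shows that reversing the potential preserves $P_I$ and exchanges $r_I^+$ and $r_I^-$. So it suffices to treat $r^-$. Write $A_Iv=(p,q)^T$, so that $P_I=p+iq$ and $P_Ir_I^-=p-iq$.

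(a) The quantity $\operatorname{Im}(p\bar q)$ starts at $1$ and does not decrease when a factor $A(z-V(n))$ is applied. Hence
$$|p+iq|^2-|p-iq|^2=4\operatorname{Im}(p\bar q)\ge4.$$
For real $z$, $|P_I|^2=\|A_I\|_{HS}^2+2$, which gives the last claim.

(b) Insert the identity matrix $(vv^*+\bar v\bar v^*)/2$ between $A_{I'}$ and $A_I$.

(c) Put the difference over a common denominator. Since $\det A_{I'}=1$, the numerator has modulus $2|\det(A_Iv,v)|=2|P_Ir_I^-|$.

(d) Each step replaces $q/p$ by $(z-V(n)-q/p)^{-1}$. By induction, $|q/p|\le1/(t-1)$ and $|p|\ge(t-1)^{|I|}$. In the second case the same recursion gives $q/p=1/z+O(R|z|^{-2})$. ∎

The zeros $z_j$ of the monic polynomial $P_I$ lie in the open lower half-plane. For $\operatorname{Im}z\ge0$ put $\Phi_I=\sum_j\operatorname{Log}(z-z_j)$. This is a continuous logarithm of $P_I$, and hence a smooth periodic function of $(\omega,\alpha)$.

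Write $\Phi_L=\Phi_{[0,L)}$. By Lemma 1(b),
$$\delta_L:=\Phi_{[-L,L)}-\Phi_{[-L,0)}-\Phi_{[0,L)}=\operatorname{Log}\frac{1+r^-_{[-L,0)}r^+_{[0,L)}}2. \tag{1}$$
The branches agree because both sides tend to $0$ at infinity. The right side also defines $\delta_L$ for all complex $|z|\ge R$. By Lemma 1,
$$|\operatorname{Im}\delta_L|<\pi/2,\qquad |\delta_L+2i/z|\le CR|z|^{-2}\quad(|z|\ge R). \tag{2}$$
The second bound persists for $|\operatorname{Im}\omega_1|\le\rho/L$.

Finally, $|P_I|\le e^{S|I|}$ whenever $|z|\le R$ and $|\operatorname{Im}\theta_n|\le2\rho$ on $I$.

**Lemma 2.** Let $E\in[-R,R]$, $I\subset[-L,L]$, $j\in\{1,2\}$ and $K\ge1$. As functions of $\omega_j\in\mathbb T$, with the other variables fixed,
$$\operatorname{Var}(\operatorname{Im}\Phi_I)\le CSL^{j+1},\qquad \operatorname{Var}\big(\min(\operatorname{Re}\Phi_I,K)\big)\le CKSL^{j+1}.$$
In particular, $\operatorname{Var}(\operatorname{Re}\Phi_I)\le CS^2L^{j+2}$.

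*Proof.* Write $t=\omega_j$ and $P=P_I$. Both $P(t)$ and $P^\#(t)=\overline{P(\bar t)}$ are holomorphic and bounded by $e^{3SL}$ on $|\operatorname{Im}t|\le\rho L^{-j}$. Cover $\mathbb T$ by $CL^j$ discs of radius $\rho L^{-j}/2$ with real centres. Let $t_0$ be one of the centres.

Real solutions of $\operatorname{Im}\Phi_I\equiv s\pmod\pi$ are zeros of $e^{-is}P-e^{is}P^\#$. At $t_0$ this function has modulus at least $m(s)=|\sin(s-\operatorname{Im}\Phi_I(t_0))|$.

The equation $\operatorname{Re}\Phi_I=s$ has real solutions only if $0\le s\le3SL$. They are zeros of $PP^\#-e^{2s}$, whose modulus at $t_0$ is at least $m(s)=|s-\operatorname{Re}\Phi_I(t_0)|$.

In either case, Jensen's formula bounds the number of solutions in the disc by $C(SL+\log^+(1/m(s)))$. Total variation is the integral of the number of solutions over the level $s$. Integrate over $[0,\pi]$ or $[0,K]$ respectively, and sum over the discs. ∎

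## 3. An invariant distribution that detects the spectrum

For Lipschitz $\Psi:\mathbb T^d\to\mathbb C$ define
$$\mathcal D\Psi=\sum_{m\in\mathbb Z}\int_{\mathbb T^d}\Psi\,g(\theta_m)\,d\omega .$$
For $M\ge1$, split $\mathcal D=\mathcal D_{\le M}+\mathcal D_{>M}$ according to the size of $|m|$.

We need two elementary estimates. First, on any torus,
$$\sum_{|\xi_j|\ge B}|\widehat\Psi(\xi)|^2\le CB^{-1}\|\Psi\|_\infty\|\partial_j\Psi\|_1. \tag{3}$$
Indeed, the squared $L^2$ distance between $\Psi$ and its translate by $s$ in $\omega_j$ is at most $2s\|\Psi\|_\infty\|\partial_j\Psi\|_1$. Apply Parseval's identity and average over $0\le s\le1/B$.

Second, Weyl's inequality gives, for $\alpha\in DC(c,\nu)$ and $k\ne0$,
$$\sup_t\Big|\sum_{m=1}^Ne(k\alpha m^2+tm)\Big|\le C|k|N^{1-1/(2\nu)}. \tag{4}$$
To check the exponent, let $q$ be the largest continued-fraction denominator of $\alpha$ not exceeding $N$. Then $q\ge(cN)^{1/\nu}$, and the square of the sum is at most
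$$C\sum_{0\le j\le2|k|N}\min(N,\|j\alpha\|^{-1})\le C\frac{|k|N}{q}(N+q\log2q).$$

**Lemma 3.** The series defining $\mathcal D\Psi$ converges absolutely, and $|\mathcal D_{\le M}\Psi|\le CM^{1/2}\|\Psi\|_2$. Moreover:

(i) $|\mathcal D_{>M}\Psi|\le CM^{-1/2}\|\partial_1\Psi\|_2$.

(ii) If $d\ge3$, then $|\mathcal D_{>M}\Psi|\le CM^{-1/2}(\|\Psi\|_\infty\|\partial_2\Psi\|_1)^{1/2}$.

(iii) If $d=2$ and $\alpha\in DC(c,\nu)$, then $|\mathcal D_{>M}\Psi|\le CM^{-1/(2\nu)}\|\partial_1\Psi\|_1$.

Only the constant in (iii) depends on $c,\nu$.

*Proof.* We have $\hat g(0)=0$ and $\sum|\hat g(k)|<\infty$. So it suffices to prove the bounds with $g$ replaced by $e(k\,\cdot)$, uniformly in $k\neq0$. The terms are then
$$e(k\alpha m^d)\,\widehat\Psi(-k,-km,\dots,-km^{d-1}),$$
and these frequencies are distinct. Cauchy–Schwarz gives absolute convergence, the bound on $\mathcal D_{\le M}$, and (i).

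For (ii), (3) bounds the contribution of $M'<|m|\le2M'$ by
$$C(M')^{1/2}\big((M')^{-2}\|\Psi\|_\infty\|\partial_2\Psi\|_1\big)^{1/2}.$$
Sum over $M'=2^lM$, $l\ge0$.

For (iii), integration by parts turns the $m$-th term into $-(2\pi ikm)^{-1}\int\partial_1\Psi\,e(k\theta_m)$. By (4) and partial summation,
$$\Big|\sum_{M<|m|\le M'}\frac{e(k\theta_m)}{km}\Big|\le CM^{-1/(2\nu)}$$
uniformly in $\omega$ and $M'$. ∎

The functional $\mathcal D$ is real and annihilates constants. It satisfies
$$\mathcal D(\Psi\circ T)=\mathcal D\Psi,\qquad \mathcal D(\phi(\theta_n))=\int_{\mathbb T}\phi g .$$
The first identity is a shift of the summation index. The second holds because the $\theta_n$ are pairwise independent and uniformly distributed.

From now on, $L$ runs over powers of $2$. Define
$$W_L(z)=\frac1L\,\mathcal D\Phi_L(z).$$
These functions are analytic in the upper half-plane and continuous up to $\mathbb R$. By invariance,
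$$W_1(z)=\int_{\mathbb T}\operatorname{Log}(z-\lambda f+2i)\,g,\qquad W_{2L}-W_L=\frac{\mathcal D\delta_L}{2L}. \tag{5}$$
Apply Lemma 3(i) with $M=L$ to $\delta_L+2i/z$, using (2) and Cauchy's estimate in $\omega_1$. This gives
$$|\mathcal D\delta_L(z)|\le CRL^{1/2}|z|^{-2}\qquad(|z|\ge R). \tag{6}$$
Thus $W_L\in H^2$. Moreover, the $W_L$ extend to $|z|\ge R$, converge uniformly there, and satisfy
$$W_L(z)=-\lambda\|g\|_2^2\,z^{-1}+O_\lambda(|z|^{-2}) \tag{7}$$
uniformly in $L$.

**Lemma 4.** If $E\in\mathbb R\setminus\Sigma$, then $\operatorname{Im}W_L(E)\to0$.

*Proof.* By Johnson's theorem there are invariant stable and unstable lines. We first check that they are $C^1$ in $\omega$. If $\psi=\psi_s+\psi_u$ is the corresponding decomposition of a solution, then
$$\psi_s1_{n\ge0}-\psi_u1_{n<0}=(H_\omega-E)^{-1}\big(\psi(0)1_{\{-1\}}-\psi(-1)1_{\{0\}}\big).$$
So the projections onto the two lines are affine functions of four resolvent entries. These entries are $C^1$ by the resolvent identity, because the resolvent kernel decays exponentially (Combes–Thomas) while $\partial_jV(n)$ grows polynomially.

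On the cover $\mathbb R^d$, choose real $C^1$ unit vector fields $\xi_u,\xi_s$ spanning the lines, with dual covectors $\ell_u,\ell_s$. Lift $T$ to an affine map. Then
$$P_{[0,L)}(\omega)=\mu_L(\omega)\,(v^*\xi_u)(T^L\omega)\,(\ell_uv)(\omega)\,(1+\varepsilon_L(\omega)).$$
Here $\mu_L$ is real, continuous and nonzero, and the periodic function $\varepsilon_L$ is the ratio of the stable contribution to the unstable one.

The function $\varepsilon_L$ is exponentially small. It is a product of $O(L)$ fixed nonvanishing $C^1$ functions evaluated along the orbit, so its logarithmic derivatives grow only polynomially in $L$. Hence $\|\varepsilon_L\|_{C^1}\to0$.

The functions $v^*\xi_u$ and $\ell_uv$ do not vanish and are periodic up to sign. Each therefore has an argument that is the sum of a linear function and a periodic $C^1$ function. Call the periodic parts $p_1$ and $p_2$. Then
$$\operatorname{Im}\Phi_L=p_1\circ T^L+p_2+\operatorname{Arg}(1+\varepsilon_L)+\text{an affine function}.$$
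All other terms are periodic, so the affine function is constant. It follows that $\mathcal D\operatorname{Im}\Phi_L=\mathcal Dp_1+\mathcal Dp_2+o(1)$. Divide by $L$. ∎

## 4. The limit in Hardy space

**Lemma 5.** Let $\Psi$ be a Lipschitz periodic function of $(\omega,\alpha)$ with $|\Psi|\le K$. Suppose its variation in $\omega_j$ is at most $KL^{j+1}$ for $j=1,2$, for all values of the other variables.

* If $d\ge3$, then $|\mathcal D\Psi|\le CKL^{3/4}$ for every $\alpha$.
* If $d=2$, then $\int_{DC(c,1.01)}|\mathcal D\Psi|^2\,d\alpha\le CK^2L^{9/5}$.

*Proof.* For $d\ge3$, use Lemma 3(ii) with $M=L^{3/2}$.

For $d=2$, take $M=L^{9/4}$. Lemma 3(iii) gives $|\mathcal D_{>M}\Psi|\le CKL^{2-9/8.08}\le CKL^{9/10}$.

Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ consists of the Fourier modes whose $\alpha$-frequency has modulus less than $B=L^{7/2}$. By (3), $\|\Psi_2\|^2_{L^2(\mathbb T^3)}\le CK^2L^{-1/2}$. The bound on $\mathcal D_{\le M}$, which needs only $L^2$ regularity, gives
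$$\int|\mathcal D_{\le M}\Psi_2|^2d\alpha\le CK^2L^{7/4}.$$

Now fix $k\ne0$. As a function of $\alpha$, the integral $\int\Psi_1e(k\theta_m)\,d\omega$ has frequencies within $B$ of $km^2$. Any integer is within $B$ of $km^2$ for at most $CB^{1/2}$ values of $m$. Cauchy–Schwarz and Parseval's identity give
$$\int\Big|\sum_{|m|\le M}\int\Psi_1e(k\theta_m)\,d\omega\Big|^2d\alpha\le CB^{1/2}\|\Psi_1\|^2_{L^2(\mathbb T^3)}\le CK^2L^{7/4}.$$
Sum over $k$ with weights $\hat g(k)$, using the triangle inequality in $L^2(d\alpha)$. ∎

**Proposition 6.** Fix $\lambda>0$. The following holds for every irrational $\alpha$ if $d\ge3$, and for almost every $\alpha$ if $d=2$.

The functions $W_L$ converge in $H^2$, and almost everywhere on $\mathbb R$, to a function $W$. The set
$$Y=\{E\in\mathbb R:\operatorname{Re}W(E)\ne0,\ \operatorname{Im}W(E)\ne0\}$$
has positive measure. Almost every $E\in Y$ lies in $\Sigma$ and has $\gamma(E)>0$. If $d\ge3$, then $\operatorname{Im}W_L$ converges uniformly on $\mathbb R$.

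*Proof.* Let $E\in[-R,R]$ and $L\ge2$. By (2) and Lemma 2, Lemma 5 applies with $K=CS\log L$ to $\operatorname{Im}\delta_L$ and to
$$\Psi_L=\min(\operatorname{Re}\Phi_L,\,20\log L).$$
The sets $DC(c,1.01)$, $c>0$, cover almost every $\alpha$. So, for the stated $\alpha$,
$$\sum_LL^{-19/10}\int_{-R}^R\big(|\mathcal D\operatorname{Im}\delta_L|^2+|\mathcal D\Psi_L|^2\big)\,dE<\infty. \tag{8}$$

By (5), (6) and (8), $\sum_L\|\operatorname{Im}(W_{2L}-W_L)\|_{L^2(\mathbb R)}<\infty$. The real parts have the same norms. This proves convergence in $H^2$ and almost everywhere. For $d\ge3$, Lemma 5 and (6) also give uniform convergence of the imaginary parts.

By (7), $W\not\equiv0$. Thus $W^2$ is a nonzero element of $H^1$, and it cannot be real almost everywhere. This says that $|Y|>0$. By Lemma 4, $Y\subset\Sigma$ up to a null set.

It remains to show that $\operatorname{Re}W=0$ almost everywhere on $\{\gamma=0\}$. By (8), $\mathcal D\Psi_L/L\to0$ for almost every $E$. The remainder
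$$\Xi_L=\operatorname{Re}\Phi_L-\Psi_L=\log^+\big(L^{-20}|P_{[0,L)}|\big)$$
satisfies $\Xi_L^2\le L^{-20}|P_{[0,L)}|$. By Kotani theory, $\|\Xi_L\|_2=O(L^{-10})$ for almost every fixed $E$ with $\gamma(E)=0$. Also $\|\Xi_L\|_\infty\le SL$, and $\|\partial_j\Xi_L\|_1\le CS^2L^{j+2}$ for $j=1,2$. Lemma 3(ii) or (iii) with $M=L^8$ now gives $\mathcal D\Xi_L\to0$. ∎

**Proof of Theorem A(2).** The function $\operatorname{Im}W$ is continuous. The open set $\{\operatorname{Im}W\ne0\}$ contains $Y$, and it lies in $\Sigma$ by Lemma 4. ∎

For $d=2$ we still need continuity of $\operatorname{Im}W$ near typical points of $Y$. We derive it from the positivity of $\gamma$ just proved.

## 5. Large deviations for $d=2$

In this section $d=2$, $\alpha\in DC(c,\nu)$ and $E\in[-R,R]$. Write $x=\omega_1$ and $y=\omega_0$, so that $T^j(x,y)=(x+2j\alpha,\theta_j)$. Put
$$u_n=\frac{\log^+|P_{[0,n)}|}{Sn},\qquad \Gamma_n=\int_{\mathbb T^2}u_n,\qquad \Gamma=\frac{\gamma(E)}S.$$
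By Lemma 1, $nu_n$ is subadditive along orbits, $\Gamma=\lim\Gamma_n=\inf\Gamma_n$, and $|u_n\circ T-u_n|\le2/n$.

On $|\operatorname{Im}x|\le\rho/n$, $|\operatorname{Im}y|\le\rho$, the function $u_n$ is plurisubharmonic with values in $[0,1]$. Its mean and its supremum over a torus with fixed imaginary parts are convex functions of those imaginary parts. Consequently:

$(*)$ If $|\operatorname{Im}x|\le r/n$ and $|\operatorname{Im}y|\le r\le\rho$, the mean and the supremum exceed their values on the real torus by at most $r/\rho$.

By (4), geometric sums, Fejér approximation and the Erdős–Turán inequality, there is $\tau=\tau(\nu)\in(0,1/4)$ with the following two properties.

* Birkhoff averages of length $N$ of a Lipschitz function $\phi$ on $\mathbb T^2$ are uniformly within $C\operatorname{Lip}(\phi)N^{-3\tau}$ of $\int\phi$.
* The sequence $(x+2j\alpha)_{0\le j<N}$ has discrepancy at most $CN^{-3\tau}$.

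Set
$$\sigma=\tau/30,\qquad \beta=\lceil4/\tau\rceil,\qquad \epsilon=\epsilon(N)=N^{-3\sigma},$$
so that $\epsilon^5=N^{-\tau/2}$. An *$N$-rectangle* is a rectangle with $x$-side $\epsilon/N$ and $y$-side $\epsilon$.

**Lemma 7.** For all large $N$ the following hold.

(a) If $\ell\le N^\tau$, then $\sup_{\mathbb T^2} u_N\le\Gamma_\ell+CN^{-\tau}$.

(b) Suppose $\sup_{\mathbb T^2} u_N\le\Lambda+\epsilon$, and every $N$-rectangle contains a point where $u_N\ge\Lambda-3\epsilon$. Then
$$|\{|u_N-\Lambda|>N^{-\sigma}\}|\le e^{-N^\sigma}. \tag{9}$$

*Proof.* (a) Subadditivity, averaged over the $\ell$ ways of cutting $[0,N)$ into blocks of length $\ell$, gives
$$u_N\le\frac1N\sum_{0\le j<N}u_\ell\circ T^j+\frac{2\ell}N.$$
Average $u_\ell$ over polydiscs of radii $(r/\ell,r)$, with a smooth weight that is radial in each variable. The result $\tilde u$ satisfies $\tilde u\ge u_\ell$ and $\operatorname{Lip}(\tilde u)\le C\ell/r$. By $(*)$, $\int\tilde u\le\Gamma_\ell+Cr$. Take $r=N^{-\tau}$ and apply the Birkhoff estimate to $\tilde u$.

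(b) Let $(x_0,y_0)$ be the given point of an $N$-rectangle. By $(*)$, for a suitable $C$ and every angle $\varphi$, the subharmonic function
$$w(\zeta)=u_N(x_0+\epsilon\zeta\cos\varphi/N,\ y_0+\epsilon\zeta\sin\varphi)-\Lambda-C\epsilon$$
is nonpositive on $|\zeta|<10$. Also $w(0)\ge-(C+3)\epsilon$.

Apply Cartan's estimate and integrate in polar coordinates. The proportion of the rectangle on which $u_N<\Lambda-N^{-\sigma}$ is at most $C\exp(-N^{2\sigma}/C)$. Cover $\mathbb T^2$ by $N$-rectangles of total area at most $4$. There are no upward deviations, because $\epsilon<N^{-\sigma}$. ∎

**Proposition 8.** For $0<b\le1$ there is $n_*=n_*(b,f,c,\nu)$ with the following property. Suppose $n\ge\max(n_*,S)$, $\Lambda\ge2b$, and
$$|\{|u_k-\Lambda|>b/100\}|\le e^{-n^\sigma}\qquad(k=n,2n). \tag{10}$$
Then $\Gamma\ge b$, and
$$|\mathcal D\operatorname{Im}(\delta_{2L}-\delta_L)|\le C_bS/L\qquad(L\ge n^\beta). \tag{11}$$

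*Proof.* **Step 1: one change of scale.** Assume (10) with only $\Lambda\ge b$. Put $w=2u_{2n}-u_n$ and $\Lambda'=\int w$. We claim that (9) holds with $\Lambda'$ whenever $n^\beta\le N\le2n^{\beta^2}$.

Let $\mathcal B$ be the set of $\omega$ such that $T^j\omega$ lies in one of the sets in (10) for some $0\le j\le N$. For large $n_*$ we have $|\mathcal B|\le N^{-10}$.

Off $\mathcal B$, the avalanche principle applies to consecutive blocks of length $n$ in $[0,N)$, with $\log\mu=0.9Sn\Lambda$. For these blocks and their adjacent pairs, $\log|P_I|=\log\|A_I\|+O(\mu^{-2})$. Averaging over the $n$ possible positions of the blocks gives
$$u_k=\frac1k\sum_{0\le j<k}w\circ T^j+O(n/k)\quad\text{off }\mathcal B,\qquad n^2\le k\le N. \tag{12}$$

Note that $n\le N^{\tau/4}$. Integrate (12) with $k=\lfloor N^\tau\rfloor$ and use Lemma 7(a). This gives
$$\sup u_N\le\Lambda'+C\epsilon^5 .$$

By Lemma 2 and $S\le n$, the function $x\mapsto\int w(x,y)\,dy$ has variation at most $Cn^3$. Outside a set of $x$ of measure $N^{-5}$, the slice of $\mathcal B$ over $x$ has measure at most $N^{-5}$. For these $x$, (12) and Koksma's inequality give
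$$\int u_N(x,y)\,dy\ge\Lambda'-C\epsilon^5.$$
Together with the upper bound, this implies $|\{y:u_N(x,y)<\Lambda'-\epsilon\}|\le C\epsilon^4<\epsilon$. Since $N^{-5}<\epsilon/N$, Lemma 7(b) applies and proves the claim.

**Step 2: iteration.** Put $n_0=n$, $\Lambda_0=\Lambda$, and
$$n_{i+1}=n_i^\beta,\qquad \Lambda_{i+1}=2\Gamma_{2n_i}-\Gamma_{n_i}.$$
As long as $\Lambda_i\ge b$, Step 1 gives (10) for $(n_{i+1},\Lambda_{i+1})$. Integrating (10) and (9) gives
$$|\Lambda_1-\Lambda_0|\le3b/100+6e^{-n^\sigma},\qquad |\Lambda_{i+1}-\Lambda_i|\le Cn_i^{-\sigma}\quad(i\ge1).$$
For large $n_*$ it follows that all $\Lambda_i\ge b$, and that $|\Lambda_i-\Gamma|\le Cn_i^{-\sigma}$ for $i\ge1$. Thus $\Gamma\ge b$ and
$$|\{|u_N-\Gamma|>\Gamma/100\}|\le e^{-N^\sigma}\qquad(N\ge n^\beta). \tag{13}$$

**Step 3: proof of (11).** Consider the seven half-open intervals of length $L$ or $2L$ with endpoints in $\{0,\pm L,\pm2L\}$. By (13), off a set of measure $7e^{-L^\sigma}$, each of them satisfies
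$$\big|\log|P_I|-\gamma|I|\big|\le\gamma|I|/100.$$
There, by Lemma 1(c), each of the two factors $r^\pm$ in (1) changes by at most $2e^{-1.96\gamma L}$ when $L$ is doubled. By Lemma 1(b), $|1+r^-r^+|\ge2e^{-0.04\gamma L}$ at scale $L$. So $|\operatorname{Im}(\delta_{2L}-\delta_L)|\le Ce^{-\gamma L}$ off the exceptional set.

Since $\gamma\ge b$, (2) now gives
$$\|\operatorname{Im}(\delta_{2L}-\delta_L)\|_2\le C_be^{-L^\sigma/2}.$$
The variation of this function in $x$ is at most $CSL^2$. Lemma 3(iii) with $M=L^{6\nu}$ gives (11). ∎

## 6. Proof of Theorem A(1)

Take $\alpha$ for which Proposition 6 holds and which, for every $\nu>1$, lies in some $DC(c,\nu)$. Almost every $\alpha$ qualifies. Define $\tau,\sigma,\beta$ using $\nu=2$.

**A convergence rate at almost every energy.** For each $\omega$, $\delta_L$ belongs to $H^2$ as a function of $z$. By (2),
$$\|\operatorname{Re}\delta_L\|_{L^2(\mathbb R)}=\|\operatorname{Im}\delta_L\|_{L^2(\mathbb R)}\le C_\lambda.$$
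Since $2LS(\Gamma_{2L}-\Gamma_L)=\int\operatorname{Re}\delta_L\,d\omega$, we get $\|\Gamma_L-\Gamma\|_{L^2[-R,R]}\le C_\lambda/L$. Hence $\sum_LL(\Gamma_L-\Gamma)^2<\infty$ almost everywhere.

It follows that almost every $E_0\in Y$ has all of these properties:

* $E_0\in\Sigma$ and $\Gamma(E_0)>0$;
* $\operatorname{Im}W_L(E_0)$ has a nonzero limit;
* $\Gamma_L(E_0)-\Gamma(E_0)\le L^{-1/2}$ for all large dyadic $L$.

Fix such an $E_0$.

**Large deviations at $E_0$.** Lemma 7(a), with a dyadic $\ell\in(N^\tau/2,N^\tau]$, gives $\sup u_N\le\Gamma+C\epsilon^5$ for all large $N$.

Suppose that $u_N<\Gamma-3\epsilon$ on an entire $N$-rectangle $Q$. Then $u_N<\Gamma-\epsilon$ on $T^jQ$ for $0\le j\le\epsilon N$. These sets have disjoint projections to the $x$-axis, because for some $c'>0$
$$\|2j\alpha\|\ge c'(2\epsilon N)^{-1-\sigma}>\epsilon/N\qquad(1\le j\le\epsilon N).$$
Their total measure is therefore at least $\epsilon^3$. Hence
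$$\Gamma\le\Gamma_N\le\Gamma+C\epsilon^5-\epsilon^4,$$
which is impossible for large $N$. By Lemma 7(b), (9) holds at $E_0$ with $\Lambda=\Gamma(E_0)$ for all large $N$.

**A neighbourhood of $E_0$.** Put $b=\Gamma(E_0)/2$. Fix a large $n\ge\max(n_*,S)$ with $n^{-\sigma}<b/200$. The functions $u_n$ and $u_{2n}$ are continuous in $E$, uniformly in $\omega$. So (10) holds with $\Lambda=2b$ for every $E$ in an open interval $U\ni E_0$.

By Proposition 8, $\gamma\ge\gamma(E_0)/2$ on $U$. Summing (11) shows that $\mathcal D\operatorname{Im}\delta_L$ is bounded on $U$, uniformly in $L$. By (5), $\operatorname{Im}W_L$ converges uniformly on $U$. The limit is continuous and nonzero at $E_0$. By Lemma 4, a neighbourhood of $E_0$ lies in $\Sigma$. ∎

In both parts of Theorem A we have proved more:
$$\text{almost every point of }Y\text{ is an interior point of }\Sigma. \tag{14}$$

## 7. Proof of Theorem B

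Let $G=(z-H_\omega)^{-1}$ and $\eta=\operatorname{Im}z>0$. Let $G_0$ be the resolvent for $\lambda=0$. As in Lemma 4, $G(0,0)$ is $C^1$ in $\omega$. Put
$$\Psi^\lambda=\lambda^{-1}(G-G_0)(0,0)=\sum_nG_0(0,n)f(\theta_n)G(n,0).$$
Then $\partial_1\Psi^\lambda=\sum_nnf'(\theta_n)G(0,n)^2$.

Let $X$ denote multiplication by $n$. The identity $[X,G]=G[X,H_\omega]G$ gives $\|XG1_{\{0\}}\|\le2\eta^{-2}$. So Lemma 3(i) yields
$$|\mathcal D\Psi^\lambda|\le C(\eta^{-2}+\eta^{-3}). \tag{15}$$
Also $\|G-G_0\|\le C\lambda\eta^{-2}$. Hence $\Psi^\lambda$ and $\partial_1\Psi^\lambda$ converge as $\lambda\to0$, uniformly in $(\omega,\alpha)$. By Lemma 3(i), uniformly in $\alpha$,
$$\mathcal D\Psi^\lambda\to\|g\|_2^2\sum_nG_0(0,n)^2=\|g\|_2^2\,\frac{z}{(z^2-4)^{3/2}}. \tag{16}$$

Next we show that $W'=\mathcal D\,G(0,0)=\lambda\mathcal D\Psi^\lambda$. Both sides are analytic, so it suffices to compare Laurent series at infinity. The coefficient of $z^{-p-1}$ in $W_L'$ is $L^{-1}\mathcal D\operatorname{tr}\widetilde H_{[0,L)}^{\,p}$. All but $O(p)$ of the diagonal entries are translates of $H_\omega^p(0,0)$ by powers of $T$. The others are translates of functions that do not depend on $L$, once $L$ is large. So the coefficient tends to $\mathcal D\,H_\omega^p(0,0)$, as required.

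Suppose now that (14) holds and that $\Sigma\cap J$ has empty interior. Then $W^2$ is real almost everywhere on $J$, so it extends analytically across $J$. By Lemma 4, it is nonnegative on the dense open set $J\setminus\Sigma$, and hence on all of $J$. Thus $W$ itself is real almost everywhere on $J$ and extends across $J$ by reflection.

Suppose this occurs along a sequence $(\lambda_k,\alpha_k)$ with $\lambda_k\to0$. By (15) and reflection, the subharmonic functions $\log|W'/\lambda_k|$ have a common locally integrable majorant. So the functions $W'/\lambda_k$ are locally uniformly bounded on $(\mathbb C\setminus\mathbb R)\cup J$. By Vitali's theorem, the limit in (16) is then real on $J$. But its boundary values on $(-2,2)\setminus\{0\}$ are nonzero and purely imaginary, a contradiction. ∎

## 8. Proof of Theorem C

Let $\lambda$ be large, so that $S=\log\lambda+O(1)$, and let $E\in[-R,R]$. Since $f$ is analytic and non-constant, there is $a\in(0,1/2]$ such that
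$$|\{y:|f(y)-t|<s\}|\le Cs^{2a}\qquad(t\in\mathbb R,\ s>0). \tag{17}$$
Take $s=\lambda^{-1/2}$. By (1), (2), (5) and Lemma 1(d),
$$\operatorname{Im}W_1(E)=\pi\int_{\{f>E/\lambda\}}g+O(\lambda^{-a}),\qquad \|\operatorname{Im}\delta_L\|_2^2\le C\min(1,L\lambda^{-a}). \tag{18}$$

We claim that, for some $a'\in(0,a)$,
$$\sup_L|\operatorname{Im}W_L(E)-\operatorname{Im}W_1(E)|\le CS\lambda^{-a'}. \tag{19}$$

*Case $d\ge3$.* By (18), $\|\operatorname{Im}\delta_L\|_2\le C(L\lambda^{-a})^{1/8}$. Lemmas 2 and 3(ii), with $M=L^{3/2}\lambda^{a/8}$, give
$$|\mathcal D\operatorname{Im}\delta_L|\le CSL^{7/8}\lambda^{-a/16}.$$
Summing (5) proves (19).

*Case $d=2$.* Let $n=\lceil S\rceil$. By (17), off a set of measure $Cn\lambda^{-a/500}\le e^{-n^\sigma}$, we have $|E-V(j)|\ge\lambda^{0.999}$ for $0\le j<2n$. There Lemma 1(d) gives $0.995\le u_n,u_{2n}\le1$. So (10) holds with $\Lambda=1$ and $b=1/2$, and (11) follows.

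Let $L_1$ be the largest power of $2$ not exceeding $\lambda^{a/(12\nu)}$. Then $L_1\ge n^\beta$ for large $\lambda$. For $L\le L_1$, use (18) and Lemmas 2 and 3(iii) with $M=\lambda^{a/2}$:
$$|\mathcal D\operatorname{Im}\delta_L|\le CSL^2\lambda^{-a/(4\nu)}\le CS/L_1 .$$
By (11), the bound $CS/L_1$ extends to all $L>L_1$. Summing (5) proves (19).

*Conclusion.* There is $c_f>0$ such that
$$\int_{\{f>t\}}g\ge c_f\min(\max f-t,\ t-\min f)\qquad(\min f<t<\max f). \tag{20}$$
Indeed, if $t\ge\int f$, the integrand is nonnegative. Since $f$ is Lipschitz, $\{f>t\}$ contains an interval of length at least $(\max f-t)/C$ on which $g\ge\frac12\max g$. If $t<\int f$, use $\int_{\{f>t\}}g=-\int_{\{f\le t\}}g$ and argue at a minimum of $f$.

Take $\kappa=a'/2$, and let $E/\lambda\in[\min f+\lambda^{-\kappa},\max f-\lambda^{-\kappa}]$. By (18)–(20), for large $\lambda$,
$$\inf_L\operatorname{Im}W_L(E)\ge\pi c_f\lambda^{-\kappa}-CS\lambda^{-2\kappa}>0.$$
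Lemma 4 gives $E\in\Sigma$. ∎
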